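# A virtual noise approach to coordinate descent with random permutations

Claude

*Autonomous unpublished manuscript*

**Abstract:** Coordinate descent is often run by visiting the $n$ coordinates in a fresh random order in every epoch. The general guarantees for this rule can be worse than those for independent sampling by a factor of order $n^2$, and it has been an open problem whether this loss is real. We show that it is not. For every coordinatewise smooth convex function, one reshuffled epoch achieves in expectation at least half the gain of a proximal step, and the factor one half is sharp. The convergence rates of independent sampling follow up to absolute constants. The proof adapts the virtual noise method of optimum design. We also show that the reshuffled and the random scan Gibbs sampler have the same spectral gap per sweep up to absolute constants. For least squares with separable penalties or constraints the one-epoch inequality holds up to a factor $\log n$, which is necessary.

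## 1 Introduction and motivation

Coordinate descent, the Gauss–Seidel and Kaczmarz iterations and the Gibbs sampler all update one component at a time, so each needs a rule for choosing the next component. Independent uniform sampling has had a dimension-free theory since Nesterov (2012). A fixed cyclic order can be slower by a factor of order $n^2$ (Sun and Ye, 2021). Practitioners often prefer a third rule, which draws a new random permutation for every pass (cf. Hsieh et al., 2008; Shalev-Shwartz and Zhang, 2013; Wright, 2015).

Whether this rule is always about as fast as independent sampling has remained open, even for quadratic functions (cf. Lee and Wright, 2019; Sun et al., 2020; Kim et al., 2025). The difficulty is that the current iterate depends on which coordinates are still available.

A suitable tool comes from experimental design with correlated observations. Pázman, Hainy and Müller (2021), developing a proposal of Pázman and Müller (1998), avoid the choice of a subset by keeping all observations and perturbing each with a *virtual noise*. The variance of the noise encodes the degree to which an observation is absent. In the present paper we regard the unvisited coordinates as such a design, and we let the noise accumulate during the epoch. This answers the question affirmatively for all coordinatewise smooth convex functions.

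Section 2 states the results and Section 3 examines their sharpness on examples. All proofs are in the appendix.

## 2 Problem description and theory

### 2.1 The setup

Let $H=H_1\oplus\dots\oplus H_n$ be an orthogonal sum of real Hilbert spaces, called blocks. We write $x_j$ for the component of $x$ in $H_j$, and $x_U=\sum_{j\in U}x_j$. Let $f:H\to\mathbb R$ be convex and differentiable, with

$$
f(x+h)\le f(x)+\langle\nabla f(x),h\rangle+\tfrac12\|h\|^2\qquad\text{for all }x\in H,\ h\in H_j,\ j=1,\dots,n. \tag{1}
$$

A *step* in block $j$ replaces $x$ by $x-\{\nabla f(x)\}_j$. An *epoch* makes one step in each block, in uniformly random order, and leads from $x$ to a random point $x^+$. Different epochs use independent orders.

The block norms absorb the step sizes. If $f$ is defined on $\mathbb R^n$ and has coordinatewise Lipschitz constants $L_j$, then (1) holds for $\|x\|^2=\sum_j L_jx_j^2$, and the step is the usual one, $x_j\leftarrow x_j-\partial_jf(x)/L_j$. For a quadratic function, taking the diagonal blocks of the Hessian as metrics gives exact block minimization.

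Our benchmark is the *proximal gain*

$$
G(x)=\sup_{y}\left\{f(x)-f(y)-\tfrac12\|y-x\|^2\right\}, \tag{2}
$$

the difference between $f$ and its Moreau envelope. We denote by $\mu$ the modulus of strong convexity of $f$ in the norm of $H$. For a quadratic function with Hessian $A$ scaled to unit diagonal, $\mu=\lambda_{\min}(A)\le1$, while $\Lambda=\lambda_{\max}(A)$ may be as large as $n$.

### 2.2 Some techniques from the literature

Under independent sampling, $n$ steps multiply the expected optimality gap by at most $(1-\mu/n)^n$ (Nesterov, 2012). Richtárik and Takáč (2014) extended this to separable nonsmooth terms. Bounds that hold for every order, such as those of Beck and Tetruashvili (2013), apply to random permutations too, but they involve the global smoothness constant. The example of Sun and Ye (2021) shows that this is unavoidable for a fixed order.

For general quadratics, Oswald and Zhou (2017) used the randomness of the order to obtain the factor $1-\mu/(1+\Lambda)^2$ per epoch. Sun et al. (2020) bounded the mean iterate, rather than the mean objective, and lost a factor $n$ against independent sampling. Rates comparable to independent sampling were proved for special families of Hessians by Lee and Wright (2019), Wright and Lee (2020), Gürbüzbalaban et al. (2020) and Kim et al. (2025). The last authors conjecture for all quadratics an asymptotic factor of at most $\max\{(1-1/n)^n,(1-\mu/n)^{2n}\}$.

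Recht and Ré (2012) proposed to compare sampling with and without replacement through a noncommutative arithmetic–geometric mean inequality. That inequality is false (Lai and Lim, 2020; De Sa, 2020). We know of no earlier bound for reshuffled epochs that is free of both $n$ and $\Lambda$ and valid for all quadratics.

### 2.3 Virtual noise

Consider observations with covariance matrix $A$ and regression vector $g$. The information in a subset $U$ is $g_U^\top A_U^{-1}g_U$, where $A_U$ is the principal submatrix. Pázman et al. (2021) replace it by

$$
g^\top(A+W)^{-1}g,\qquad W=\operatorname{diag}\left(\kappa\,\frac{1-p_j}{p_j}\right), \tag{3}
$$

where $p_j\in[0,1]$ is the degree of presence of observation $j$. They prove that (3) is concave in $p$ for $\kappa<\lambda_{\min}(A)$, and so obtain a computable upper bound for all exact designs. An equivalent relaxation was given by Liu et al. (2016).

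We use the device in the opposite direction. Let $A$ have unit diagonal, let $f(x)=g^\top x+\frac12x^\top Ax$, and let $U$ contain each index independently with probability $p$. Then

$$
E\,f(y_U/p)=g^\top y+\tfrac12\,y^\top\left(A+\frac{1-p}{p}\,I\right)y. \tag{4}
$$

This calculation is familiar from dropout (Wager et al., 2013). Minimizing over $y$ shows that with $\kappa=1$ the virtual noise information (3) is a *lower* bound for the mean information of $U$. At $p=1/2$ it equals $2G(0)$.

The unvisited coordinates can thus imitate any move $y$. The price is a noise that depends on the diagonal of $A$ only, and not on $\Lambda$.

During an epoch, the imitation must also cancel the steps already taken. We therefore accompany the iterate by a *virtual iterate* $z$, which starts at an arbitrary point $y$ and agrees with the true iterate on all visited blocks. Its unvisited blocks are adjusted so that $z$ is a martingale. The increments of this martingale are the virtual noise, and their cost can be charged to the progress of the true iterate. Potentials built from an auxiliary sequence are common in the analysis of independent sampling (cf. Fercoq and Richtárik, 2015). The particular sequence used here appears to be new.

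**Theorem 1.** *If $f$ is convex and satisfies (1), then for every $x\in H$*

$$
f(x)-E\,f(x^+)\ \ge\ \frac{n}{2n-1}\,G(x)\ \ge\ \frac12\,G(x).
$$

Example 1 shows that $1/2$ cannot be replaced by a larger constant. Convergence rates follow by the usual arguments, which we state for a general constant $\theta$.

**Corollary 1.** *Let $f$ be a closed convex function with a minimizer. Suppose that an epoch never increases $f$, and that $f(x)-E f(x^+)\ge\theta G(x)$ whenever $f(x)$ is finite. Let $\Delta_k$ be the expected optimality gap after $k$ epochs.*

*(a) If $f$ is $\mu$-strongly convex, then*

$$
\Delta_k\le\left(1-\frac{\theta\mu}{1+\mu}\right)^k\Delta_0 .
$$

*(b) If every point of the initial sublevel set is within distance $R$ of a minimizer, then $\Delta_k\le\varepsilon$ as soon as*

$$
k\ge\frac2\theta\left(\frac{R^2}{\varepsilon}+\log\frac{\Delta_0}{\varepsilon}\right).
$$

*Under the assumptions of Theorem 1, both statements hold with $\theta=1/2$.*

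Thus $2(1+1/\mu)\log(\Delta_0/\varepsilon)$ reshuffled epochs suffice, against $(1/\mu)\log(\Delta_0/\varepsilon)$ in the classical bound for independent sampling.

### 2.4 Products of projections

In the linear case the virtual noise information describes an epoch from both sides. Let $P_1,\dots,P_n$ be orthogonal projections of arbitrary rank in a real Hilbert space $K$, and let $\pi$ be a uniformly random permutation. Put

$$
T=(I-P_{\pi(n)})\cdots(I-P_{\pi(1)}),\qquad S=\sum_{j=1}^nP_j,\qquad M=S(I+S)^{-1}.
$$

**Theorem 2.** *The operator $E\,T$ is self-adjoint, and in the Löwner ordering*

$$
\frac{n}{2n-1}\,M\ \preceq\ I-E\,T^*T\ \preceq\ 4M,\qquad\qquad \frac14\,M\ \preceq\ I-E\,T\ \preceq\ 2M .
$$

If $S\succeq\lambda I$, every sweep therefore multiplies the mean squared norm by at most $1-\lambda/\{2(1+\lambda)\}$. The theorem covers block Gauss–Seidel, multiplicative Schwarz and Kaczmarz iterations, with $K$ taken as the closed span of the ranges of the $P_j$. Its upper bounds show that, for $\lambda=\inf\operatorname{spec}S\le1$, the order $\lambda$ is correct on every instance.

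### 2.5 Penalties and constraints

The lasso, nonnegative least squares and the dual problem of a support vector machine have objectives of the form

$$
f(x)=\tfrac12\Big\|b+\sum_{j=1}^nB_jx_j\Big\|^2+\sum_{j=1}^n\psi_j(x_j). \tag{5}
$$

Here the $B_j:H_j\to K$ are linear maps, normalized so that $\|B_j\|\le1$, and the $\psi_j$ are proper closed convex functions. With the current residual $r=b+\sum_iB_ix_i$, a step in block $j$ now adds to $x_j$ the minimizer of

$$
h\mapsto\langle r,B_jh\rangle+\tfrac12\|h\|^2+\psi_j(x_j+h).
$$

The virtual iterate of Section 2.3 may violate the constraints. We therefore use the static form (4) of the noise, together with a bound on the displacement of the residual.

**Theorem 3.** *For $f$ as in (5) and every $x$ with $f(x)<\infty$,*

$$
f(x)-E\,f(x^+)\ \ge\ \frac{G(x)}{9\log_2n+24}.
$$

*Hence Corollary 1 holds with $\theta=1/(9\log_2n+24)$.*

Example 3 shows that the logarithm cannot be removed from this inequality.

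## 3 Examples

### 3.1 General considerations

Table 1 compares the guaranteed numbers of epochs per unit of $\log(\Delta_0/\varepsilon)$. In the first row an epoch means $n$ steps. The examples that follow are all evaluated analytically.

Table 1: Guarantees for $\mu$-strongly convex objectives

| Rule | Objective | Epochs | Reference |
|---|---|---|---|
| independent | (1) | $1/\mu$ | Nesterov (2012) |
| cyclic, worst case | quadratic | order $n^2/\mu$ | Sun and Ye (2021) |
| reshuffled | quadratic | $(1+\Lambda)^2/\mu$ | Oswald and Zhou (2017) |
| reshuffled | (1) | $2(1+\mu)/\mu$ | Theorem 1 |
| reshuffled | (5) | $(9\log_2n+24)(1+\mu)/\mu$ | Theorem 3 |

### 3.2 Example 1: equicorrelated directions

Let $e_0,\dots,e_n$ be orthonormal, let $0<\rho<1$, and let $P_j$ project onto the unit vector $a_j=\sqrt\rho\,e_0+\sqrt{1-\rho}\,e_j$. Start a sweep at $e_0$. Since $\langle a_i,a_j\rangle=\rho$ for $i\neq j$, after $k$ steps the current vector has inner product $\sqrt\rho\,(1-\rho)^k$ with every unvisited $a_j$. For every order, therefore,

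$$
1-\|Te_0\|^2=\sum_{k=0}^{n-1}\rho(1-\rho)^{2k}\le\frac1{2-\rho}.
$$

The Gram matrix of the $a_j$ has the all-ones vector as an eigenvector, with eigenvalue $1-\rho+n\rho$. This gives

$$
\langle e_0,Me_0\rangle=\frac{n\rho}{2-\rho+n\rho}.
$$

For $\rho=n^{-1/2}$ and $n\to\infty$, the first quantity tends to $1/2$ and the second to $1$. By Section A.3 they are twice the two quantities compared in Theorem 1, for a quadratic $f$. The constant $1/2$ is therefore sharp.

### 3.3 Example 2: the Gibbs sampler

Let $\nu$ be a probability distribution on a product of $n$ standard Borel spaces, not concentrated at one point. Let $K$ consist of the centred functions in $L^2(\nu)$, and let $I-P_j$ be the conditional expectation given all coordinates except the $j$th.

One step of the random scan sampler has transition operator $I-S/n$ and spectral gap $\gamma=\lambda/n$, where $\lambda=\inf\operatorname{spec}S$. Testing with a function of one coordinate shows that $\lambda\le1$. One reshuffled sweep has transition operator $E\,T$.

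By Jensen's inequality and Theorem 2,

$$
\|E\,T\|^2\le\|E\,T^*T\|\le1-\frac{\lambda}{2(1+\lambda)}\le1-\frac\lambda4 .
$$

The last inequality of Theorem 2 gives $\|E\,T\|\ge1-2\lambda$. Hence, for every target distribution,

$$
\frac{n\gamma}{8}\ \le\ 1-\|E\,T\|\ \le\ 2n\gamma .
$$

A reshuffled sweep is thus worth $n$ random scan steps, up to absolute constants. For a fixed order, the gap of a whole sweep can be as small as order $\gamma/n$ (He et al., 2016; Gaitonde and Mossel, 2024).

### 3.4 Example 3: a constrained case

Consider

$$
f(x)=\tfrac12\Big(\sum_jx_j\Big)^2-\sum_j\beta_jx_j,\qquad x\ge0,
$$

which is of the form (5). For $\ell=1,\dots,L$, let $2^{L-\ell+1}$ of the coefficients $\beta_j$ equal $\ell$, so that $n=2^{L+1}-2$. Start at $x=0$.

A step in coordinate $j$ sets $x_j=(\beta_j-\sum_{i\ne j}x_i)_+$ and lowers $f$ by $x_j^2/2$. Hence $\sum_ix_i$ is the running maximum of the visited coefficients, and $f$ changes only at the records of this sequence.

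When the current maximum is $\ell<L$, the next record is uniform among the coordinates with $\beta_j>\ell$. Its increment $i\in\{1,\dots,L-\ell\}$ has probability proportional to $2^{-i}$, and so has second moment at most $6$. There are at most $L$ records, which gives $f(0)-Ef(x^+)\le3L$.

On the other hand, let $y$ equal $L/2$ on the two coordinates with $\beta_j=L$ and vanish elsewhere. Then (2) gives $G(0)\ge L^2/4$. Consequently

$$
f(0)-Ef(x^+)\le\frac{12}{L}\,G(0),\qquad L=\log_2(n/2+1),
$$

so the order $1/\log n$ in Theorem 3 is optimal.

## 4 Discussion

Virtual noise was introduced to bound the information of exact designs from above. With a larger variance it bounds from below what a random subset of coordinates can achieve, and in martingale form it tolerates the dependence caused by sampling without replacement. As a result, reshuffled coordinate descent has the rates of independent sampling, up to absolute constants, for all convex functions satisfying (1).

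Several finer questions remain. For small $\mu$ the conjecture of Kim et al. (2025) predicts a factor of about $1-2\mu$ per epoch on quadratics. We obtain about $1-\mu/2$, which confirms the order but not the constant. For heavily overdetermined systems, where $\lambda$ is large, Theorem 2 gives only a constant factor per sweep, whereas independent sampling gives $e^{-\lambda}$. Example 3 concerns a single epoch and leaves open whether the logarithm affects the long-run rate. Finally, our arguments do not cover one random permutation reused in all epochs, or nonquadratic losses combined with nonsmooth penalties.

## Appendix

### A.1 Proof of Theorem 1 on the gain of an epoch

**Lemma A1: the cost of the noise.** *Let $U$ be a set of $m\ge2$ blocks, let $d=d_U$, and let $J$ be uniform on $U$. Then for every $z\in H$*

$$
E\,f\left(z+\frac{d-m\,d_J}{m-1}\right)\le f(z)+\frac{m}{2(m-1)^2}\,\|d\|^2 .
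$$

*Proof.* Put $v=z+d/(m-1)$. Apply (1) at $v$ with $h=-m\,d_J/(m-1)$. Since $E\,d_J=d/m$ and $E\|d_J\|^2=\|d\|^2/m$, the left-hand side is at most

$$
f(v)+\langle\nabla f(v),z-v\rangle+\frac{m}{2(m-1)^2}\,\|d\|^2 .
$$

By convexity, the first two terms sum to at most $f(z)$. ∎

**Proof of Theorem 1.** Fix $y\in H$. We index the states of the epoch by the number $m=n,n-1,\dots,0$ of unvisited blocks. Let $U^m$ be the set of these blocks and $x^m$ the iterate, so that $x^n=x$ and $x^0=x^+$. Put

$$
u^m=-\{\nabla f(x^m)\}_{U^m}.
$$

Given the past, the next block $J$ is uniform on $U^m$. Moreover, $x^{m-1}=x^m+u^m_J$ and $U^{m-1}=U^m\setminus\{J\}$.

Define vectors $w^m$ supported on $U^m$ by

$$
w^n=y-x,\qquad w^{m-1}=\left(\frac{m\,w^m-u^m}{m-1}\right)_{U^{m-1}}\quad(m\ge2).
$$

The virtual iterate is $z^m=x^m+w^m$. Our potential is

$$
V_m=m^2\left\{f(z^m)-f(x^m)+\tfrac12\|w^m\|^2\right\}\quad(m\ge1),\qquad V_0=0 .
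$$

Fix $m\ge1$. Write $u=u^m$ and $w=w^m$, and let $E_m$ denote expectation given the past at state $m$. Condition (1) gives $f(x^m+u_J)\le f(x^m)-\frac12\|u_J\|^2$, so

$$
\delta_m:=f(x^m)-E_mf(x^{m-1})\ \ge\ \frac{\|u\|^2}{2m}. \tag{6}
$$

Since $w$ is supported on $U^m$, convexity gives

$$
-\langle u,w\rangle=\langle\nabla f(x^m),w\rangle\le f(z^m)-f(x^m). \tag{7}
$$

Suppose first that $m\ge2$, and put $d=w-u$. Then $w^{m-1}$ is $w+d/(m-1)$ with block $J$ deleted. Therefore

$$
z^{m-1}-z^m=u_J-w_J+\frac{d-d_J}{m-1}=\frac{d-m\,d_J}{m-1},
$$

and Lemma A1 yields

$$
E_mf(z^{m-1})\le f(z^m)+\frac{m}{2(m-1)^2}\,\|w-u\|^2 .
$$

Each block of $U^m$ remains unvisited with probability $(m-1)/m$, so

$$
E_m\|w^{m-1}\|^2=\frac{\|mw-u\|^2}{m(m-1)} .
$$

Combining the last two displays with the definition of $\delta_m$, we obtain

$$
E_mV_{m-1}\le(m-1)^2\left\{f(z^m)-f(x^m)+\delta_m\right\}+\frac m2\,\|w-u\|^2+\frac{m-1}{2m}\,\|mw-u\|^2 . \tag{8}
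$$

For $m=1$, (8) reads $0\le\frac12\|w-u\|^2$. It thus holds for all $m\ge1$.

The last two terms of (8) add up to

$$
\frac{m^2}{2}\,\|w\|^2-(2m-1)\langle u,w\rangle+\frac{m^2+m-1}{2m}\,\|u\|^2 .
$$

We bound the second summand by (7) and the third by (6). Since $(m-1)^2+(2m-1)=m^2$ and $(m-1)^2+(m^2+m-1)=2m^2-m$, this gives

$$
E_mV_{m-1}\le V_m+(2m^2-m)\,\delta_m\le V_m+(2n^2-n)\,\delta_m ,
$$

where the last step uses $\delta_m\ge0$.

Now take expectations and sum over $m$. The expected values of the $\delta_m$ add up to $f(x)-Ef(x^+)$, and $z^n=y$. Hence

$$
0\le n^2\left\{f(y)-f(x)+\tfrac12\|y-x\|^2\right\}+(2n^2-n)\left\{f(x)-Ef(x^+)\right\}.
$$

Rearranging and taking the supremum over $y$ completes the proof. ∎

### A.2 Proof of Corollary 1

Let $x^*$ be a minimizer closest to $x$, and put $\Delta=f(x)-f(x^*)$. We insert $y=x+s(x^*-x)$ with $s\in[0,1]$ into (2).

(a) Strong convexity gives

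$$
G(x)\ge s\Delta+\tfrac12\left\{\mu s(1-s)-s^2\right\}\|x-x^*\|^2 .
$$

The braces vanish for $s=\mu/(1+\mu)$. Thus $G(x)\ge\mu\Delta/(1+\mu)$, and the claim follows by induction over the epochs.

(b) We may assume $R>0$. All iterates stay in the initial sublevel set, where $G(x)\ge s\Delta-s^2R^2/2$. The choice $s=\Delta/(R^2+\Delta)$ gives

$$
G(x)\ge\frac{\Delta^2}{2(R^2+\Delta)}.
$$

The right-hand side is convex in $\Delta$, so Jensen's inequality yields

$$
\Delta_k-\Delta_{k+1}\ge\frac{\theta\,\Delta_k^2}{2(R^2+\Delta_k)} .
$$

The function $\chi(t)=R^2/t-\log t$ is convex and decreasing, with $\chi'(t)=-(R^2+t)/t^2$. As long as the gaps are positive, it follows that $\chi(\Delta_{k+1})\ge\chi(\Delta_k)+\theta/2$. Hence $\chi(\Delta_k)\ge k\theta/2-\log\Delta_0$. For the stated $k$ this is at least $\chi(\varepsilon)$, so $\Delta_k\le\varepsilon$. ∎

### A.3 Proof of Theorem 2 on projections

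Reversing the permutation turns $T$ into $T^*$ and preserves the law of $\pi$. Hence $E\,T$ is self-adjoint.

Let $H_j$ be the range of $P_j$, and let $H$ be the external orthogonal sum of these spaces. Define $B:H\to K$ by $Bx=\sum_jx_j$. Then $B^*e=(P_je)_j$ and $BB^*=S$. Fix $e\in K$ and put

$$
f(x)=\tfrac12\|e+Bx\|^2 .
$$

This function satisfies (1) with equality. A step in block $j$ replaces the residual $r=e+Bx$ by $(I-P_j)r$. An epoch started at $0$ therefore ends at a point $u$ with $e+Bu=Te$.

The ridge regression formula gives

$$
G(0)=\tfrac12\|e\|^2-\tfrac12\langle e,(I+S)^{-1}e\rangle=\tfrac12\langle e,Me\rangle .
$$

Since $f(0)-f(u)=\frac12(\|e\|^2-\|Te\|^2)$, Theorem 1 yields the lower bound for $I-E\,T^*T$.

Applying Pythagoras' theorem at each step gives $\|e\|^2-\|Te\|^2=\|u\|^2$. Expanding $\|e+Bu\|^2$, we deduce

$$
2\langle e,(I-T)e\rangle=-2\langle e,Bu\rangle=\|u\|^2+\|Bu\|^2 . \tag{9}
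$$

In particular $I-E\,T\succeq\frac12(I-E\,T^*T)\succeq\frac14M$.

For the upper bounds, put $q=(I+S)^{-1}e$. Then $e=q+Sq$ and $\|B^*q\|^2+\|Sq\|^2=\langle e,Me\rangle$. By the Cauchy–Schwarz inequality,

$$
-\langle e,Bu\rangle=-\langle B^*q,u\rangle-\langle Sq,Bu\rangle\le\langle e,Me\rangle^{1/2}\left(\|u\|^2+\|Bu\|^2\right)^{1/2}.
$$

Together with (9), this shows that $\|u\|^2+\|Bu\|^2\le4\langle e,Me\rangle$ for every order. Both upper bounds follow. ∎

### A.4 Proof of Theorem 3 on penalties and constraints

After translating the variables and subtracting constants, we may assume that $x=0$ and $\psi_j(0)=0$. Write $By=\sum_jB_jy_j$ and $D=f(0)-Ef(x^+)$. For $r\in K$ put

$$
\varphi_j(r)=\max_{h\in H_j}\left\{-\langle r,B_jh\rangle-\tfrac12\|h\|^2-\psi_j(h)\right\}, \tag{10}
$$

and let $h_j(r)$ be the unique maximizer.

A block equals $0$ until it is visited. Hence the step in block $j$ at residual $r$ is $h_j(r)$. Since $\|B_j\|\le1$, this step lowers $f$ by at least $\varphi_j(r)$.

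We need two properties of $\varphi_j$:

$$
\varphi_j(r)\ge\tfrac12\|h_j(r)\|^2,\qquad \varphi_j(r')\ge\varphi_j(r)+\langle r-r',B_jh_j(r)\rangle . \tag{11}
$$

The first holds because the maximand in (10) is $1$-strongly concave and vanishes at $h=0$. The second follows by inserting $h_j(r)$ into (10) at $r'$.

Let $J_1,\dots,J_n$ be the random order and $r_k$ the residual after $k$ steps. For $0\le k\le n-1$ put $\rho_k=E\,\varphi_{J_{k+1}}(r_k)$. Then $\rho_k\ge0$ and $\sum_k\rho_k\le D$.

**Lemma A2: the displacement of the residual.** *There is a deterministic index $k\le n/2$ with*

$$
n\rho_k\le8D,\qquad E\|r_k-r_0\|^2\le6D\log_2n .
$$

*Proof.* We combine the standard one-step estimate for stochastic gradient methods with a dyadic decomposition. Let $k\le i\le n-1$, and write $J=J_{i+1}$ and $h=h_J(r_i)$. By (11),

$$
\begin{aligned}
\|r_{i+1}-r_k\|^2&=\|r_i-r_k\|^2+2\langle r_i-r_k,B_Jh\rangle+\|B_Jh\|^2\\
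&\le\|r_i-r_k\|^2+2\{\varphi_J(r_k)-\varphi_J(r_i)\}+2\varphi_J(r_i)\\
&=\|r_i-r_k\|^2+2\varphi_J(r_k).
\end{aligned}
$$

Given the first $k$ steps, $J_{i+1}$ has the same law as $J_{k+1}$. Therefore

$$
E\|r_l-r_k\|^2\le2(l-k)\rho_k\qquad(k\le l\le n). \tag{12}
$$

Let $q\ge0$ be the largest integer with $2^{q+1}-2\le n/2$. Then $q\le\log_2n$ and $n<2^{q+3}$. For $s=0,\dots,q$, consider the window $\{2^s-1,\dots,2^{s+1}-2\}$ of $2^s$ indices. Let $D_s$ be the sum of the $\rho_k$ over this window, and let $k_s$ minimize $\rho_k$ on it. Then

$$
k_0=0,\qquad 2^s\rho_{k_s}\le D_s,\qquad \sum_sD_s\le D .
$$

For $s<q$ we have $k_{s+1}-k_s\le3\cdot2^s$, so (12) gives $E\|r_{k_{s+1}}-r_{k_s}\|^2\le6D_s$. Take $k=k_q$. The Cauchy–Schwarz inequality over the $q$ increments yields $E\|r_k-r_0\|^2\le6qD$. Finally, $n\rho_k\le8\cdot2^q\rho_k\le8D$. ∎

**Proof of Theorem 3.** Take $k$ from Lemma A2. Let $U$ be the set of blocks unvisited after $k$ steps, which is a uniformly random set of size $n-k$. For $y$ with $f(y)<\infty$, put

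$$
\tilde y=\frac{n}{n-k}\,y_U .
$$

Then $E\,B\tilde y=By$. If $k\ge1$, the variance formula for sampling without replacement gives the following analogue of (4):

$$
E\|B\tilde y\|^2\le\|By\|^2+\frac{nk}{(n-k)(n-1)}\sum_j\|B_jy_j\|^2\le\|By\|^2+2\|y\|^2 . \tag{13}
$$

If $k=0$, the final bound in (13) is trivial.

By (10), for every $j$,

$$
-\langle r_k,B_jy_j\rangle-\tfrac12\|y_j\|^2-\psi_j(y_j)\le\varphi_j(r_k).
$$

Sum this over $j\in U$, multiply by $n/(n-k)$ and take expectations. Writing $r_k=r_0+(r_k-r_0)$, we obtain

$$
-\langle r_0,By\rangle-\tfrac12\|y\|^2-\sum_j\psi_j(y_j)\ \le\ n\rho_k+E\langle r_k-r_0,B\tilde y\rangle .
$$

We now use $\langle a,c\rangle\le\frac12\|a\|^2+\frac12\|c\|^2$, Lemma A2 and (13). They bound the right-hand side by

$$
(8+3\log_2n)\,D+\tfrac12\|By\|^2+\|y\|^2 .
$$

Since $f(0)-f(y)=-\langle r_0,By\rangle-\frac12\|By\|^2-\sum_j\psi_j(y_j)$, it follows that

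$$
f(0)-f(y)-\tfrac32\|y\|^2\le(8+3\log_2n)\,D .
$$

Apply this inequality to $y/3$. By convexity, its left-hand side is then at least $\frac13\{f(0)-f(y)-\frac12\|y\|^2\}$. Taking the supremum over $y$ gives $G(0)\le(24+9\log_2n)\,D$. ∎
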